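# Magnetization and Curie temperature of the quantum Heisenberg ferromagnet to first order in the inverse interaction range

Claude

*Autonomous unpublished manuscript*

**Abstract.** The spontaneous magnetization of the isotropic quantum Heisenberg ferromagnet is obtained rigorously to first order in $1/z$, where $z$ is the effective number of interacting neighbours. The result holds for every spin, in every dimension $d\ge3$, for smooth long-range (Kac) interactions. The first-order equation of state has relative error $o(1/z)$, uniformly up to a window of width $o(1/z)$ around the predicted Curie temperature. Above this window the magnetization vanishes. This proves the $1/z$ shift of the Curie temperature, including its quantum term, and a square-root law for the magnetization below the window.

## 1 Introduction

The inverse range of the interaction is a natural small parameter for a ferromagnet at temperatures comparable with the Curie temperature $T_c$. Vaks, Larkin and Pikin [1] calculated the first correction to mean-field theory with spin diagrams. Podivilov [2] derived it from an effective potential, solved the resulting equation self-consistently, and obtained a corrected value of $T_c$. A recent treatment of EuO and EuS is [3]. These calculations are formal. They bound neither the higher orders nor the effect of the gapless spin waves.

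The existence of an ordered phase was proved only in 2026, at sufficiently low temperature [4]. Bloch's law for finite-range interactions in three dimensions followed [5]. Critical temperatures are known on the complete graph [6] and, to second order in the inverse degree, for the associated loop model on trees [7]. For the Ising model with Kac interaction, $T_c$ tends to its mean-field value [8]. To my knowledge, even this leading-order statement has been open for the quantum Heisenberg ferromagnet.

Here the first-order theory is proved. Let $j$ be the exchange normalized to sum one, let $1/z=\sum_xj(x)^2$, and let $T_0$ be the mean-field critical temperature. We will show that, for some $a>0$,

$$\frac{T_c}{T_0}=1-\sigma+O(z^{-1-a}),\qquad \sigma=\Big(1+\frac1{2S(S+1)}\Big)\sum_{k\ge2}j^{*k}(0)+\frac1{4S(S+1)\,z},\tag{1}$$

and obtain the magnetization with the same relative accuracy.

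Section 2 bounds all spin fluctuations by the transverse correlator, using the Lee–Yang theorem. Section 3 proves an infrared bound for that correlator. Section 4 derives the equation of state and states the main theorem.

The replacement of loops by a Markov walk through a determinant identity is due to [4], as is the use of sparse sets to control obstacles to that walk. Lemma 3 is a version of this identity in a magnetic field. In [4] the walk has almost the whole lattice at its disposal, whereas near $T_c$ it has only a fraction of order $z^{-1/2}$. The main new step, Lemma 4, shows that this thin set is still evenly spread.

## 2 Loop functional for averages of the spin operators

Consider spins $S$ on a torus $\Lambda$ of side $L$ in dimension $d\ge3$, with Gibbs weight $e^{-H}$,

$$H=-\frac J2\sum_{x,y}j(x-y)\,\mathbf S_x\cdot\mathbf S_y-h\sum_xS_x^3,\qquad J=J_0/T,\quad 0\le h\le1 .$$

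Here $j(0)=0$, $\sum j=1$, and $j(x)$ is proportional to $\psi(x/\ell)$ for $x\ne0$. The profile $\psi\ge0$ is smooth, even and supported in $[-1,1]^d$, with $\psi(0)>0$. Then $z\asymp\ell^d$ and

$$j\le C/z,\qquad \int_p|\hat j(p)|\le C/z,\qquad j^{*k}\le Ck^{-3/2}/z,\tag{2}$$

where $\int_p$ is the normalized integral over the Brillouin zone. The last bound follows from $|\hat j(p)|\le1-c\min(1,\ell^2p^2)$.

Put $m=\langle S^3_x\rangle$. The spontaneous magnetization $m_*$ is the right derivative at $h=0$ of $\lim_L|\Lambda|^{-1}\log\operatorname{Tr}e^{-H}$, and $T_c=\sup\{T:m_*>0\}$. The Brillouin function is concave for $\xi\ge0$, and

$$b(\xi)=v\xi-\tfrac1{30}v(6v+1)\xi^3+O(\xi^5),\qquad v=\tfrac13S(S+1),\qquad T_0=vJ_0 .$$

Fix $J_0$ and a lowest temperature $T_->0$, and put

$$\varepsilon=z^{-a},\qquad \delta=z^{-1/2}/\varepsilon .$$

Constants $c,C$ may depend on $d,S,\psi,J_0,T_-$. Those occurring as exponents of $z$ or $\varepsilon$ depend only on $d$. We choose $a$ small, then $z$ large, then $L$ large. Imaginary time runs over the circle $[0,1)$, all products are time ordered, and $\kappa$ denotes a joint cumulant. Distances are in the maximum norm.

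We use the standard loop representation [9]. Each site carries $2S$ *slots*. Three independent ingredients are sampled:

- *links*, which exchange a given slot at $x$ with a given slot at $y$ at rate $Jj(x-y)/2$;
- a uniform permutation of the slots of each site at time $0$;
- *marks*, at rate $h$ on each slot.

The trajectories close into loops. The probability $\mathbb P$ has density proportional to $2^{\#\text{unmarked loops}}$. Marked loops have spin up, and unmarked loops receive independent fair signs. This gives the joint law of the $S^3_x(t)$.

Let $R$ be the union of the marked loops, and let $r_x(t)$ be half the number of slots of $x$ lying in $R$ at time $t$. Then $r_x(t)$ is the conditional mean of $S^3_x(t)$, so $\mathbb Er_x(t)=m$.

Inserting a link $l$ joins two loops or splits one. It changes the number of unmarked loops by some $\Delta\in\{0,\pm1\}$. The Poisson insertion (Mecke) formula reads

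$$\mathbb E\sum_{l\in\omega}F(l,\omega)=\int \operatorname{rate}(dl)\;\mathbb E\big[2^{\Delta}F(l,\omega+l)\big].\tag{3}$$

Since $2^\Delta\le2$, the links are stochastically dominated by a Poisson process of twice the rate [10].

For a function $f$ of a site and of finitely many times, write

$$S^a(f)=\sum f(x,t)S_x^a(t),\qquad \|f\|^2=\langle S^1(|f|)^2\rangle .$$

The transverse correlator is positive definite and has nonnegative entries. So $\|f\|$ is increasing in $|f|$ and obeys the triangle inequality.

**Lemma 1.** *Consider any finite Heisenberg ferromagnet with real fields along axis 3.*

*(a) For $k\ge2$, $\;|\kappa(S^{a_1}(f_1),\dots,S^{a_k}(f_k))|\le C_k\prod_n\|f_n\|$.*

*(b) For $f\ge0$ and real $s$, $\;\langle e^{s(S^3(f)-\langle S^3(f)\rangle)}\rangle\le e^{Cs^2\|f\|^2}$.*

*(c) Let all fields vanish and let $\mathbf M$ be the total spin. If $\|f_n\|\le\delta_0$ and $\sum|f_n(x,t)|\langle S^3_xM^3\rangle\le\chi_0$ for every $n$, then*

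$$|\kappa(S^{a_1}(f_1),\dots,S^{a_k}(f_k),M^3)|\le C_k\,\chi_0\,\delta_0^{k-1}.$$

*If all $f_n\ge0$, one may instead take $\delta_0^4$ to be the largest modulus of a fourth cumulant of the operators $S^a(f_n)$.*

The zero-free region used in the proof is a time-dependent form of the Lee–Yang theorems of [11]. The passage from real zeros to Gaussian bounds follows [12].

*Proof.* By splitting each $f_n$ we may assume $f_n\ge0$. Let

$$X=\sum_n\big[u_{n1}S^1(f_n)+iu_{n2}S^2(f_n)+u_{n3}S^3(f_n)\big],\qquad u_{n2}\ge(u_{n1}^2+u_{n3}^2)^{1/2},$$

with real $u_{na}$, and let $P(\lambda)=\langle e^{\lambda X}\rangle$. All the matrices involved are real, so $P$ is a real entire function. We first show that its zeros are real.

By Trotter's formula, $P$ is a limit of normalized traces of products of two kinds of factors. The first is $1+c\Pi$, where $c\ge0$ and $\Pi$ transposes two slots. (The symmetrizer of a site is a limit of products of these.) The second is a one-slot factor $\gamma=e^{\beta\cdot\tau}$, where $\tau$ denotes the Pauli matrices.

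For $\operatorname{Im}\lambda<0$ we have $\operatorname{Re}\beta_2\ge|(\operatorname{Im}\beta_1,\operatorname{Im}\beta_3)|$. Therefore

$$(\beta\cdot\tau)^\dagger\tau^2+\tau^2(\beta\cdot\tau)=2(\operatorname{Re}\beta_2+\operatorname{Im}\beta_1\,\tau^3-\operatorname{Im}\beta_3\,\tau^1)\ge0,$$

and $\gamma^\dagger\tau^2\gamma\ge\tau^2$. In the eigenbasis of $\tau^2$, the polynomial $(1,\zeta)\gamma(1,\omega)^{\mathsf T}$ thus has no zero with $|\zeta|,|\omega|<1$. The corresponding polynomial for $1+c\Pi$ is

$$(1+\zeta_1\omega_1)(1+\zeta_2\omega_2)+c(1+\zeta_1\omega_2)(1+\zeta_2\omega_1).$$

It has no zero in the open unit polydisc either. Indeed, a zero would make a cross-ratio negative, so that the pairs $\zeta_n$ and $-1/\omega_n$ would interlace on a circle. But the unit circle separates these pairs.

Asano's contraction $A+B\zeta+C\omega+D\zeta\omega\mapsto A+D\zeta$ preserves the absence of zeros in the polydisc [11]. Contract all adjacent indices and let the remaining variables tend to one. Hurwitz's theorem and $P(0)=1$ give the claim.

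Hadamard factorization now yields

$$P(\lambda)=e^{\lambda\langle X\rangle}\prod_l(1+\lambda\mu_l)e^{-\lambda\mu_l},\qquad \mu_l\in\mathbb R .\tag{4}$$

So the cumulants of $X$ satisfy $\kappa_2=-\sum\mu_l^2$ and $|\kappa_k|\le(k-1)!\,|\kappa_2|^{k/2}$.

(a) The choice $X=iS^2(f)+S^3(f)$ gives $\operatorname{Var}S^3(f)\le\|f\|^2$. Together with $\langle S^+S^-\rangle\ge0$ and the Schwarz inequality, this proves the case $k=2$. For general $k$, normalize $\|f_n\|=1$. Then $\kappa_k$ is a polynomial in the $u_{na}$ that is bounded on a fixed open set. Hence its coefficients are bounded.

(b) Take $X=iS^2(f)+uS^3(f)$ with $|u|\le1$. By (4), $|e^{-\lambda\langle X\rangle}P(\lambda)|\le e^{|\lambda|^2\|f\|^2/2}$. The coefficient of $\lambda^k$ is therefore a polynomial in $u$ of degree at most $k$, bounded on $[-1,1]$ by $(e\|f\|^2/k)^{k/2}$. By Chebyshev's extremal inequality, its leading coefficient is at most $2^k$ times this bound. That coefficient is the $k$th centred moment of $S^3(f)$ divided by $k!$. Sum over $k\ge2$.

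(c) By symmetry we may use the component $M^2$. Insert a further factor $e^{i\eta M^2}$. The resulting $P(\lambda,\eta)$ has no zero when both imaginary parts are positive. It equals $w^{-S|\Lambda|}$ times a polynomial in $w=e^{i\eta}$ of degree at most $2S|\Lambda|$. For generic $\lambda$ in the upper half-plane, all roots of this polynomial have $|w|\ge1$.

It follows that $-\partial_\eta\log P(\lambda,0)$ has nonnegative imaginary part in the upper half-plane. Being real and meromorphic, it equals a constant plus $\sum_l\rho_l\lambda/(1+\lambda\mu_l)$. Here $\rho_l\ge0$, a term with $\mu_l=0$ is allowed, and $\sum\rho_l=|\kappa(X,M^2)|$.

The $k$th Taylor coefficient is thus at most $|\kappa(X,M^2)|\max|\mu_l|^{k-1}$. Use $\max\mu_l^2\le|\kappa_2|$ or $\max\mu_l^4\le|\kappa_4|$, and extract coefficients as in (a). ∎

By Jensen's inequality, (b) also holds for $r(f)=\sum f(x,t)r_x(t)$. By the Schwarz inequality it then holds for $S^3(f)-r(f)$, which gives

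$$\mathbb E\prod_{\gamma\text{ unmarked}}\cosh\big(\tfrac12 sf(\gamma)\big)\le e^{Cs^2\|f\|^2}.\tag{5}$$

Here $f(\gamma)$ is the sum of $f$ over the points of $\gamma$.

For a function $\bar f\ge0$ of the site alone, put $\|\bar f\|_D^2=\int_0^1\langle S^1(\bar f,t)S^1(\bar f,0)\rangle\,dt$.

**Lemma 2.** *If $f$ places the weight $\bar f(x)$ at an arbitrary time $t_x$, then $\|f\|^2\le\|\bar f\|_D^2+C\sum\bar f(x)^2$.*

*Proof.* For real $\phi$, the function $\langle S^1(\phi,t)S^1(\phi,0)\rangle$ is convex on $(0,1)$ and has equal end values. The total increment of its derivative is $\langle[S^1(\phi),[H,S^1(\phi)]]\rangle\le C\sum\phi^2$. So its $n$th Fourier coefficient, $n\neq0$, is at most $Cn^{-2}\sum\phi^2$.

These coefficients are real symmetric forms in $\phi$, so the bound extends to complex $\phi$. Apply it to $\bar f(x)e^{2\pi int_x}$ and sum over $n$. ∎

## 3 Transverse correlator in the ordered phase

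Let $h>0$. Call a link *inner* if both its strands lie in $R$. The *environment* consists of $R$, the site permutations, and all links that are not inner. A *line* is a trajectory in $R$, for $0<t<1$, that follows the links of the environment and ignores the inner ones.

Consider a walk in $R$ that follows the lines and the site permutations. It also jumps between slots of $R$ at the link rates, with fresh randomness in every period, and is killed at rate $h$. Let $G(p,p')$ be its expected number of visits to the space-time point $p'$ when started at $p$.

If $p,p'$ lie on the same marked loop $\gamma$, put

$$\Gamma(p,p')=\frac{e^{-h|p\to p'|}}{1-e^{-h|\gamma|}},$$

where $|\cdot|$ is the length of an arc. Otherwise put $\Gamma=0$.

**Lemma 3.** *We have $\mathbb E[\Gamma\mid\text{environment}]=G$ and $\|f\|_D^2=\frac12\mathbb E(f,Gf)$. The scalar product sums over the slots in $R$ and integrates over time.*

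*Proof.* Given the environment, the inner links form a Poisson process reweighted by $\prod_{\gamma\subset R}(1-e^{-h|\gamma|})$. Discretize time so that each step contains one Bernoulli transposition. Let $U$ be the one-step matrix on space-time, including the killing factor. The weight is then $\det(1-U)$, and $\Gamma=(1-U)^{-1}$.

A transposition differs from the identity by a matrix of rank one. So every minor of $1-U$ is affine in each Bernoulli variable, as in [4, 13]. Averaging over the independent variables gives

$$\overline{\det(1-U)\,(1-U)^{-1}}=\det(1-\overline U)\,(1-\overline U)^{-1},\qquad \overline{\det(1-U)}=\det(1-\overline U).$$

The first assertion follows in the continuum limit.

Given the links and permutations, loops are marked independently with probabilities $\tanh(h|\gamma|/2)$. Lowering a spin at $p$ and raising it at $p'$ requires a common loop, and has relative weight $e^{-h|p\to p'|}/(1+e^{-h|\gamma|})$. This is the conditional mean of $\Gamma(p,p')$, which proves the second assertion. ∎

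Write $c_{\alpha\alpha'}$ for the link rates. Along a line, $u=Gf$ satisfies

$$-\dot u_\alpha=\sum_{\alpha'\in R_t}c_{\alpha\alpha'}(u_{\alpha'}-u_\alpha)-hu_\alpha+f_\alpha .\tag{6}$$

Multiplying by $u$ and integrating over a period gives

$$(f,u)=\mathcal D:=\int_0^1\Big[\sum_{\{\alpha,\alpha'\}\subset R_t}c_{\alpha\alpha'}(u_\alpha-u_{\alpha'})^2+h\sum_{\alpha\in R_t}u_\alpha^2\Big]dt .\tag{7}$$

In particular, $(f,Gf)\le2S\sum f^2/h$.

Divide $\Lambda$ into cubic *cells* $B$ of side proportional to $\ell$, small enough that $j\ge c/z$ between adjacent cells. Distances between cells are measured in cell units. For $\phi\ge0$ define

$$f_\phi=\sum_B\phi_B\frac{1_B}{|B|},\qquad I(\phi)=\sum_{B,B'}\frac{\phi_B\phi_{B'}}{1+|B-B'|},\qquad A=z\sup_\phi\frac{\|f_\phi\|_D^2}{I(\phi)} .$$

In the rest of this section we assume

$$Jv\ge1,\qquad A\le1/\varepsilon,\qquad m\ge\varepsilon z^{-1/2}.\tag{8}$$

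By Lemma 2, with arbitrary times attached to the cells,

$$\|f_\phi\|^2\le CI(\phi)/(\varepsilon z).\tag{9}$$

Call a set of cells *sparse* if each ball of radius $\rho\ge1$ contains at most $C\rho^{1/2}$ of them. Let $r_B(t)$ be the average of $r_x(t)$ over $B$.

**Lemma 4.** *Assume (8). Let $\mathcal I$ be a sparse set of $n$ cells, let $t_B$ be arbitrary times, and put $Y=\sum_{B\in\mathcal I}r_B(t_B)$. Then*

$$\mathbb P\big(Y\le nm(1-\varepsilon^6)\big)\le e^{-n/(2\varepsilon)}.$$

*Proof.* **Tilting.** For $0\le\theta\le\varepsilon^{-7}/m$, let $Q$ have density proportional to $e^{-\theta Y}$. It suffices to prove

$$\mathbb E_QY\ge nm(1-C\varepsilon^7).\tag{10}$$

Indeed, $\partial_\theta\log\mathbb Ee^{-\theta Y}=-\mathbb E_QY$, so one can integrate in $\theta$ and apply Markov's inequality.

The relative entropy $\mathcal H$ of $Q$ is at most $\theta nm\le n\varepsilon^{-7}$. We repeatedly use

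$$\mathbb E_QV\le\mathcal H+\log\mathbb Ee^V.\tag{11}$$

With Lemma 1(b), this gives $|\mathbb E_Qr(f)-\mathbb Er(f)|\le C\|f\|\sqrt{\mathcal H}$.

Sparsity gives $I(1_{\mathcal I})\le Cn$. Hence $|\mathbb E_QY-nm|\le Cn\varepsilon^{-4}z^{-1/2}$, and (10) follows if $m\ge\varepsilon^{-11}z^{-1/2}$. From now on, assume $m<\varepsilon^{-11}z^{-1/2}$.

Put $\bar f=\sum_{B\in\mathcal I}1_B/|B|$ and $N=\lceil\varepsilon^{-96d}\rceil$. By (2), $j^{*N}*\bar f\le f_\phi$ with $\phi=\pi*1_{\mathcal I}$. Here $\pi$ has bounded mass, range at most $CN$, and values at most $CN^{-3/2}$.

Sparsity has two consequences. First,

$$\sum_{B'\in\mathcal I}(1+|B-B'|)^{-1}\le C(1+\operatorname{dist}(B,\mathcal I))^{-1/2}.$$

Second, for $\rho\le N$, a ball of radius $CN$ contains at most $CN^{1/2}\rho^d$ cells within distance $\rho$ of $\mathcal I$. With $\rho=N^{1/(2d)}$ these give $I(\phi)\le CnN^{-1/(4d)}$. So the field $u(x)=\int\mathbb E_Qr_x(t)\,dt$ satisfies

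$$\sum_x(j^{*N}*\bar f)(x)\,u(x)\ge nm-Cn\varepsilon^8z^{-1/2}\ge nm(1-C\varepsilon^7).\tag{12}$$

We will transfer this bound to $Y$ by showing that $u$ is almost superharmonic for $j$.

**Insertion.** Let $x$ run over the sites within distance $N\ell$ of $\mathcal I$. Let $W$ be the union of the cells within distance $\ell$ of these sites. Then $|W|\le nz\varepsilon^{-C}$. By (9), $\|1_{W'}\|^2\le\varepsilon^{-C}|W'|$ for any union of cells $W'\subset W$.

Call $x$ *free* if it never meets $R$. The *size at time $t$* of a loop is its number of points in $W\times\{t\}$ plus its number of points in $\bigcup_{B\in\mathcal I}B\times\{t_B\}$. Let $\lambda_x(t)$ indicate that some slot of $x$ at time $t$ lies on an unmarked loop whose size at time $t$ exceeds $z^{1/4}$.

Insert a link at time $t$ between a slot $\alpha'$ of a free site $x$ and a slot in $R$. This adds the loop of $(x,\alpha',t)$ to $R$, and $\Delta=-1$. The link can be recovered from the new configuration: it is the first link by which the marked loop, followed from a mark, enters $x$. Hence (3) gives, for every $t_1$,

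$$\mathbb E_Qr_x(t_1)\ge J\int dt\;\mathbb E_Q\Big[1_{x\text{ free}}\,(j*r)(x,t)\;\frac14\sum_{\alpha,\alpha'}1_{(x,\alpha,t_1)\sim(x,\alpha',t)}\,e^{-\theta\,\Delta Y}\Big].\tag{13}$$

Here $\sim$ means lying on the same loop, and $\Delta Y$ is the increase in $Y$.

Let $N_x$ count the links at $x$ whose strands lie on two different unmarked loops. If $x$ is free and $N_x=0$, each slot of $x$ stays on one loop for $0<t<1$. If that loop has size at most $z^{1/4}$ at some time, then $\theta\Delta Y\le C\varepsilon^{-8}z^{-1/4}$. So the last factor in (13), including the $\frac14$, is at least

$$\frac14\sum_{\alpha,\alpha'}1_{(x,\alpha,0)\sim(x,\alpha',0)}-C\Big(N_x+\varepsilon^{-8}z^{-1/4}+\int\lambda_x\,dt\Big).\tag{14}$$

Both $Y$ and $j*r$ are functions of $R$, so we may condition on $R$.

Changing the permutation at a free site leaves $R$ unchanged. Given everything else, the permutation that the loops induce on its slots has weight $2^{\#\text{cycles}}$. Under this law, two given slots share a cycle with probability $1/3$. The first term of (14) therefore has conditional mean $\frac14[2S+2S(2S-1)/3]=v$.

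A link counted by $N_x$ arises by splitting an unmarked loop, which also leaves $R$ unchanged. So (3) gives

$$\mathbb E[N_x\mid R]\le Cz^{-3/4}+C\int\mathbb E[\lambda_x(t)\mid R]\,dt .$$

Since $Jv\ge1$, we conclude that

$$\mathbb E_Qr_x(t_1)\ge(j*u)(x)-E_x,\qquad E_x=C\int\mathbb E_Q[(j*r)(x,t)\,e_x]\,dt,\tag{15}$$

where

$$e_x=\varepsilon^{-8}z^{-1/4}+1_{x\text{ not free}}+\int\lambda_x(t)\,dt\le3 .$$

**Errors.** We claim that

$$\sum_x\mathbb E_Qe_x\le nz^{3/4}\varepsilon^{-C}.\tag{16}$$

For the $\lambda_x$, apply (5) to the size function with $s=z^{-1/4}$. Since $\cosh(sk/2)\ge e^{csk}$ for $k\ge z^{1/4}$, we get

$$\log\mathbb E\exp\Big(cs\sum_x\lambda_x(t)\Big)\le s^2nz\varepsilon^{-C}.$$

Now use (11).

For the sites that are not free, take a time grid with $\lceil z^{1/4}\rceil$ equally spaced points. Such a site either meets $R$ at a grid time or has two links in one grid interval. Sites of the first kind contribute at most

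$$Cz^{1/4}\big(m|W|+\|1_W\|\sqrt{\mathcal H}\big)\le nz^{3/4}\varepsilon^{-C}.$$

Under the dominating Poisson law, a site is of the second kind with probability at most $Cz^{-1/4}$, and each link affects two sites. Finner's inequality [14] states that $\mathbb E\prod F_x\le\prod(\mathbb EF_x^2)^{1/2}$ if each independent variable enters at most two of the $F_x$. The number of these sites therefore has exponential moment at most $e^{Cz^{-1/4}|W|}$. With (11), this proves (16).

Next,

$$(j*r)(x,t)\le Cz^{-3/8}+C\sum_{B\text{ near }x}(r_B(t)-z^{-3/8})_+ .$$

Take $s=z^{9/16}$ and sum over the subsets $\mathcal U$ of cells of $W$. Lemma 1(b) gives

$$\mathbb E\,e^{s\sum_B(r_B-z^{-3/8})_+}\le\sum_{\mathcal U}e^{|\mathcal U|\,[s(m-z^{-3/8})+s^2\varepsilon^{-C}/z]}\le2^{n\varepsilon^{-C}},$$

because the square bracket is negative. By (11), $\mathbb E_Q\sum_B(r_B-z^{-3/8})_+\le nz^{-9/16}\varepsilon^{-C}$. Together with (16), this gives $\sum_xE_x\le nz^{7/16}\varepsilon^{-C}$.

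Finally, iterate (15) $N$ times, using $j^{*k}*\bar f\le C/z$. It follows that $\mathbb E_QY$ is at least the left side of (12) minus $nz^{-9/16}\varepsilon^{-C}$. For small $a$ this error is below $nm\varepsilon^7$, and (10) follows. ∎

With $n=1$, Lemma 4 gives $\mathbb E(r_B-m)_+=\mathbb E(m-r_B)_+\le2m\varepsilon^6$. Lemma 1(b) gives $\mathbb P(r_B-m>m\varepsilon^{-2})\le e^{-c/\varepsilon}$. Hence

$$\mathbb E\,r_B(t)^4\le Cm^4 .\tag{17}$$

**Proposition 5.** *Assume (8), $h\ge h_0>0$ and $L\ge L(z,h_0)$. Then $A\le C(\log z)^3$.*

*Proof.* **Bad blocks.** Group the cells into cubic *blocks* with $k_0=\lceil\log z\rceil$ cells per side, taking $L$ divisible by the block side. Distances between blocks are in block units. Let $i^+$ be the union of block $i$ and its $3^d-1$ neighbours, which we call its $*$-neighbours.

Call $i$ *good* if both of the following hold, and *bad* otherwise:

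1. $r_B(t)\ge m/2$ for all $t$ and all $B\subset i^+$;
2. every line that visits $i$ stays in $i^+$.

These conditions depend only on the environment.

Take a time grid with $\lceil z\rceil$ equally spaced points. The *link event* at $i$ is that one of two things happens. Either more than $z^{1/4}$ links touch a cell of $i^+$ in one grid interval, or a chain of $\lfloor ck_0\rfloor$ consecutive links, monotone in time, starts in $i$ and stays in $i^+$. This event is increasing and local. Its Poisson probability is smaller than every power of $1/z$, because the expected number of chains of $k$ links is at most $zk_0^dC^k/k!$.

Call $i$ *suspect* if condition 1 fails or the link event occurs. Bad blocks are suspect. A suspect block without the link event has $r_B(t)\le3m/4$ for some $B\subset i^+$ at some grid time.

Now take a sparse set of $n$ blocks at mutual distances at least $10$. If all are suspect, then at least half are suspect for the same one of these two reasons. Poisson domination, Lemma 4 and a union bound show that this has probability at most $q^n$, where $q$ is smaller than every power of $1/z$.

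We apply the binary-tree argument of [15]. Put $L_k=100^{k+1}$. Call a point of $L_k\mathbb Z^d$ *crossed* if a $*$-path of suspect blocks leads from distance at most $L_k$ of it to distance at least $2L_k$. A crossed point of level $k$ has two crossed points of level $k-1$ within distance $2L_k$, at least $L_k/3$ apart.

Descending to level $0$ produces $2^k$ suspect blocks, with at most $C^{2^k}$ possible choices. Two blocks whose ancestors separate at level $l$ are at least $L_l/4$ apart, so the set is sparse. A point of level $k$ is therefore crossed with probability at most $(Cq)^{2^k}$.

Let $\mathcal S(i,D)$ be the event that some suspect $*$-cluster of diameter $D'\ge D$ comes within distance $D'+2$ of $i$. A union bound gives

$$\mathbb P(\mathcal S(i,D))\le q^{c(1+D)^c}.\tag{18}$$

Clusters whose diameter exceeds $1/100$ of the torus occur with probability at most $q^{L^c}$ for large $L$. On that event use $(f,Gf)\le2S\sum f^2/h_0$; its contribution is negligible. Otherwise we may work in $\mathbb Z^d$.

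Fill the holes of each bad $*$-cluster, and call the maximal filled clusters *islands*. The *shell* of an island is the set of its outside $*$-neighbours. It is nearest-neighbour connected, by the theorem on exterior boundaries of finite $*$-connected sets [16]. A cluster together with its $*$-neighbours is connected and misses every other cluster. Hence islands are disjoint, and shells consist of good blocks outside all islands.

Let $\Delta_i$ be one plus the largest diameter of an island that contains $i$ or has $i$ in its shell. Put $\Delta_i=0$ if there is none. By (18), $\mathbb E\Delta_i^k\le C_kq^c$.

**Outside the islands.** Let $f=f_\phi$ and $u=Gf$. Let $\mathcal D_i(t)$ be the part of the integrand in (7) that involves a slot of $i^+$, and put

$$\mathcal E_i(t)=k_0\big(\mathcal D_i(t)/m^2z\big)^{1/2}.$$

Let $u_B(t)$ be the mean of $u$ over $B\cap R_t$. For a block $i$ outside the islands, let $U_i=u_B$ for a fixed cell $B\subset i$. On an island, let $U$ equal its value at one chosen block of the shell.

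If $i$ is good, each cell of $i^+$ has at least $cmz$ slots in $R_t$, and the rates between adjacent cells are at least $c/z$. Hence

$$|u_B-U_i|\le C\mathcal E_i\qquad(B\subset i^+,\ i\text{ outside the islands}).$$

The jump of $U$ between an island and its shell is therefore at most $C\sum_{k\in\text{shell}}\mathcal E_k$.

We use the standard lattice potential inequality

$$|U_i-\operatorname{mean}U|\le C\sum_{|k-k'|_1=1}(1+|i-k|)^{1-d}\,|U_k-U_{k'}|.$$

For every cell $B$ of a block $i$ outside the islands, it gives

$$u_B(t)\le\Psi_i(t):=C\sum_k(1+\Delta_k)^{2d}(1+|i-k|)^{1-d}\,\mathcal E_k(t).\tag{19}$$

The mean of $U$ has been absorbed here. The last term of (7) gives $U_k\le C\mathcal E_k/\sqrt{h_0}$ outside the islands, and the factor $1/\#\text{blocks}$ in the mean is much smaller than the kernel in (19) for large $L$.

**Inside the islands.** A walk that leaves an island $\mathcal J$ enters its shell. So on $\mathcal J$,

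$$u\le G(f1_{\mathcal J})+\sup_{\text{shell}}u .$$

The line through a point of a shell block $k$ stays in $k^+$. Along it, (6) gives $|\dot u|\le C\mathcal D_k^{1/2}+f$. Also, its value of $u$ differs from the mean in an adjacent cell by at most $C(\mathcal D_k/m)^{1/2}$. Averaging along the line, we obtain for $i\in\mathcal J$

$$\sup_{\text{shell}}u\le Cz\Delta_i^d\int\Psi_i\,dt+\max_{k\in\text{shell}}\max_{k^+}f .$$

Write $i(B)$ for the block containing $B$. The two cases combine to give

$$\mathcal D\le\sum_B\phi_B\int\rho_B\Psi_{i(B)}\,dt+\mathcal T,\qquad \rho_B=C\big(r_B+z\Delta_{i(B)}^d\big).\tag{20}$$

Here $\mathcal T$ is $\sum_{\mathcal J}(f1_{\mathcal J},Gf1_{\mathcal J})$ plus the terms containing $\max f$.

A pair $B,B'$ contributes to $\mathcal T$ only on the event $\mathcal A=\{\Delta_{i(B)}\ge\max(1,c|B-B'|/k_0)\}$. This event depends only on the environment, and it lies in a corresponding event $\mathcal S$ of (18).

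Given the links and permutations, $\mathcal S$ is decreasing in the independently marked loops. The quantity $\Gamma(p,p')$ is increasing in them and has conditional mean at most one. Lemma 3 and Harris's inequality give

$$\mathbb E[1_{\mathcal A}G(p,p')]=\mathbb E[1_{\mathcal A}\Gamma(p,p')]\le\mathbb P(\mathcal S).$$

By (18), therefore, $\mathbb E\mathcal T\le I(\phi)/z$.

Apply the Schwarz inequality to the first term of (20), using $\int\sum_k\mathcal E_k^2\,dt\le Ck_0^2\mathcal D/(m^2z)$. This gives

$$\mathcal D\le2\mathcal T+\frac{Ck_0^2}{m^2z}\int dt\sum_k(1+\Delta_k)^{4d}\Big(\sum_B\frac{\phi_B\,\rho_B}{(1+|i(B)-k|)^{d-1}}\Big)^2 .$$

By (17), $\mathbb E\rho_B^4\le Cm^4$. Since $d\ge3$,

$$\sum_k(1+|i-k|)^{1-d}(1+|i'-k|)^{1-d}\le C(1+|i-i'|)^{-1}.$$

Hölder's inequality now yields $\mathbb E\mathcal D\le Ck_0^3I(\phi)/z$. ∎

## 4 Equation of state and Curie temperature

Put $\xi=h+Jm$ and $J_\xi=\xi/b(\xi)$, and redefine $N=\lceil z^{1/4}\rceil$. Let $f_0$ be the normalized indicator of a cube of side $4\ell+1$. We will use three conditions:

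$$\text{(G1)}\ \ \|f_0\|\le\delta,\qquad \text{(G2)}\ \ \|j^{*N}\|\le\delta z^{-c},\qquad \text{(G3)}\ \ |J/J_\xi-1|\le z^{-1/3}.$$

By (2) and (9), the first two follow from $A\le1/\varepsilon$.

Fix a site $x$, and decouple it gradually from the other spins:

$$\mathbf X_x=J\sum_yj(x-y)(\mathbf S_y-m\mathbf e_3),\qquad H_s=H+(1-s)\,\mathbf S_x\cdot\mathbf X_x,\qquad V=\int_0^1\mathbf S_x\cdot\mathbf X_x\,dt .$$

Each $H_s$, $0\le s\le1$, is a ferromagnet. At $s=0$, the spin at $x$ is independent of the others and feels the field $\xi$. We have $\partial_s^k\langle O\rangle_s=\kappa_s(O,V,\dots,V)$.

In the $S^3$ basis, $-H_s\le-H+C\cdot\mathrm{Id}$ entrywise, and the partition functions are comparable. So the transverse correlators of $H_s$ are at most $C$ times those of $H$.

Say that a product has *degree* $q$ if it consists of components of $\mathbf S_x$ and of $q$ centred smeared spins, each of norm $O(\delta)$. Centring in state $1$ leaves a mean $O(\delta)$ in state $s$, by Lemma 1(a) and the formula for $\partial_s$. Under (G1), Lemma 1 gives two rules, uniformly in $s$:

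- **(R1)** An expectation of degree $q$ is $O(\delta^q)$.
- **(R2)** For $q\ge1$, its $h$-derivative at $h=0$ is $O(\chi\delta^{q-1})$, where $\chi=\partial_hm|_{h=0}\ge v$.

For (R2), the derivative either inserts $M^3$ or acts on $m$. In the first case, expand in cumulants and apply Lemma 1(c), after multiplying each factor $\mathbf S_x$ by $\delta$. In the second case it gives $\chi$ times an expression of degree at least $q-1$.

Put $\mu=\langle X_x^3\rangle_0$. Since $\langle X^3_x\rangle_1=0$, we have $\mu=-\int\kappa_s(X_x^3,V)\,ds$, which has degree two. Also, $m-b(\xi)$ equals $b'\mu$ plus a remainder of degree two. So (G1) alone implies

$$m=b(\xi)+O(\delta^2),\qquad \chi=v(1+J\chi)+O(\chi\delta),\tag{21}$$

the second relation being at $h=0$.

We also need the time derivative $\dot{\mathbf X}_x=[H_0,\mathbf X_x]$. Apart from a term of the form $h\,\mathbf e_3\times\mathbf X_x$, it is proportional to $\sum j(x-y)j(y-w)\,\mathbf S_y\times\mathbf S_w$. Write $j(y-w)$ as a Fourier integral and use (2). Then this sum is an integral, with bounded total weight, of products of two smeared spins of norm $O(\delta)$. The two rules apply to these products.

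For a single spin in the field $\xi$, the longitudinal covariance is $b'$. The transverse one is

$$g(t)=\tfrac12\langle S^+(t)S^-(0)\rangle=\frac{b\,e^{-\xi t}}{1-e^{-\xi}},\qquad \int_0^1g=\frac b\xi\ge b' .$$

Using convolution on the time circle, define

$$K^*_\parallel=\sum_{k\ge1}J_\xi^{k+1}j^{*(k+1)}(0)\,b'^k,\qquad K^*_\perp(t)=\sum_{k\ge1}J_\xi^{k+1}j^{*(k+1)}(0)\,g^{*k}(t).$$

**Lemma 6.** *Assume (G1)–(G3). In the states $s=0$ and $s=1$, and at arbitrary times, the longitudinal covariance of $\mathbf X_x$ is $K^*_\parallel+O(\delta^2z^{-c})$, and $\frac12\langle X_x^+(t)X_x^-(0)\rangle=K^*_\perp(t)+O(\delta^2z^{-c})$. The cumulants of $\mathbf X_x$ of orders $k=3,4$ are $O(\delta^kz^{-c})$.*

*Proof.* Let $F=\prod_{n\le q}X_0^{a_n}(t_n)$ with $q\le3$, and let $F_n$ omit the $n$th factor. In each factor, separate the term containing $\mathbf S_x$. Its coefficient is $Jj(x)=O(\delta^2)$.

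Expand to first order in $s$, and return to the state $s=1$ by (R1). With $\mathbf g$ the single-spin covariance matrix, this gives

$$\langle(\mathbf S_x(t)-m\mathbf e_3)F\rangle=\int\mathbf g(t-t')\langle\mathbf X_x(t')F\rangle\,dt'+Jj(x)\sum_n\mathbf g(t-t_n)\,\mathbf e_{a_n}\langle F_n\rangle+O(\delta^{q+2}).$$

Convolve with $Jj$ and iterate $N$ times. In the basis $(+,-,3)$, the kernel $J\mathbf g$ is diagonal and positive, with integrals at most $1+z^{-1/3}$. So its first $N$ convolution powers are bounded.

The accumulated error is $O(N\delta^{q+2})$. The remaining iterated term is $O(\delta^{q+1}z^{-c})$, by (G2) and Lemma 1(a). Replacing $J$ by $J_\xi$ and extending the series to infinity changes the covariance by $O\big(z^{-1}(Nz^{-1/3}+N^{-1/2})\big)$.

We obtain Wick's recursion with the stated covariances and error $O(\delta^{q+1}z^{-c})$. Passing to $s=0$ costs one further degree. ∎

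The first-order correction is

$$\Phi(\xi)=\tfrac12b''K^*_\parallel+\int_0^1\partial_\xi g(t)\,K^*_\perp(1-t)\,dt .\tag{22}$$

The Fourier coefficients of $g$ are $g_\nu=b/(\xi-i\nu)$, $\nu\in2\pi\mathbb Z$. Use $\int_p\hat j=0$ and

$$\prod_\nu(1-\lambda g_\nu)=\frac{\sinh\frac12(\xi-\lambda b)}{\sinh\frac12\xi}.$$

With $n(\omega)=1/(e^\omega-1)$, this gives

$$\Phi(\xi)=\int_p\Big\{\frac{b''}2\,\frac{J_\xi\hat j}{1-b'J_\xi\hat j}-(1-b'J_\xi\hat j)\big[n(\xi(1-\hat j))-n(\xi)\big]\Big\}.\tag{23}$$

This is the correction of [1, 2] with $J$ replaced by $J_\xi$. The replacement keeps the spin waves exactly gapless.

Put $w=\sum_{k\ge2}j^{*k}(0)$. For small $\xi$,

$$J_\xi g=1+\xi(\tfrac12-t)+O(\xi^2),\qquad (J_\xi g)^{*k}=1+O(\xi^2)\quad\text{uniformly in }k\ge2 .$$

By (2), $K^*_\parallel$ and $K^*_\perp$ both equal $w/v+O(\xi/z)$, and

$$\int(t-\tfrac12)K^*_\perp\,dt=-\frac{J_\xi^2b}{12z}+O(\xi^2/z).\tag{24}$$

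Moreover, $\partial_\xi g=v(\frac12-t)+O(\xi)$ and $\int\partial_\xi^2g\,dt=b'''(0)/3$ at $\xi=0$. Hence

$$\Phi(\xi)=\xi\Big[\frac{5b'''(0)\,w}{6v}-\frac1{12z}\Big]+O(\xi^2/z)=-v\sigma\xi+O(\xi^2/z),\tag{25}$$

with $\sigma$ as in (1). Put $T_1=T_0(1-\sigma)$.

**Proposition 7.** *Assume (G1)–(G3).*

*(a) If $m\ge\varepsilon z^{-1/2}$, then $|m-b(\xi)-\Phi(\xi)|\le Cmz^{-1-c}$.*

*(b) If $h=0$, then $\chi\le v+(T_1/T+Cz^{-1-c})\chi$.*

*Proof.* Let $K_\parallel$ be the time-averaged longitudinal covariance of $\mathbf X_x$ at $s=0$, and let $K_\perp(t)=\frac12\langle X_x^+(t)X_x^-(0)\rangle_0$. Expand $\langle S^3_x\rangle_s$ and $\langle X^3_x\rangle_s$ about $s=0$ through degree three. At $s=1$ this gives

$$m-b=b'\mu+(\tfrac12b''+bb')K_\parallel+\int\partial_\xi g(t)K_\perp(1-t)\,dt+\mathcal R_1,\qquad 0=\mu+bK_\parallel+\mathcal R_2 .$$

Eliminating $\mu$,

$$m-b=\tfrac12b''K_\parallel+\int\partial_\xi g(t)K_\perp(1-t)\,dt+\mathcal R .\tag{26}$$

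The error $\mathcal R$ consists of Taylor remainders of degree four and of four kinds of terms with bounded smooth coefficients: $\mu^2$, $\mu^3$, $\mu$ times a second cumulant, and third cumulants.

Comparison of $K_\perp$ with its linear interpolant gives

$$\int(t-\tfrac12)K_\perp\,dt=-\tfrac1{12}\big[K_\perp(0+)-K_\perp(1-)\big]+O(\sup|K_\perp''|).\tag{27}$$

The bracket is $\frac12\langle[X^+_x,X^-_x]\rangle_0=J^2\sum_yj(x-y)^2\langle S_y^3\rangle_0$. This equals $J^2/z$ times the sum of $m$ and a term of degree two. Also, $K_\perp''=-\frac12\langle\dot X_x^+(t)\dot X_x^-(0)\rangle_0$.

(a) Here $\xi\asymp m$. By Lemma 6, $\mathcal R=O(\delta^4+\delta^3z^{-c})$, which is within the stated error for small $a$.

Since $b''=O(\xi)$, replacing $K$ by $K^*$ in (26) costs

$$O(\xi\delta^2z^{-c})+v\int(t-\tfrac12)(K_\perp-K^*_\perp)\,dt .$$

If $\xi\ge z^{-c/2}$, Lemma 6 bounds the integral by $C\xi\delta^2z^{-c/2}$. If $\xi<z^{-c/2}$, use (24), (27) and $K''_\perp=O((\xi+\delta)^2\delta^2)$. The leading terms cancel by (21) and (G3). What remains is

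$$O\big(\xi z^{-4/3}+\xi^2\delta^2+\delta^4\big).$$

In both cases the error is $O(mz^{-1-c})$, with a smaller $c$.

(b) Differentiate (26) at $h=0$, where $\mu=0$ and $\partial_h\xi=1+J\chi=O(\chi)$.

By (R2), all terms of $\partial_h\mathcal R$ are $O(\chi\delta^3)$, except those containing $\kappa_0(X,X,X,M^3)$. These are $O(\chi\delta^2z^{-c/2})$, by the last sentence of Lemma 1(c) and the fourth-cumulant bound in Lemma 6.

Again by (R2), the derivative of (27) is $-J^2\chi/(12z)+O(\chi\delta^3)$. Finally, Lemma 6 gives $K_\parallel,K_\perp=w/v+O(\delta^2z^{-c})$. Thus

$$\chi=\Big(v+\frac{5b'''(0)w}{6v}\Big)(1+J\chi)-\frac{vJ^2\chi}{12z}+O(\chi z^{-1-c}).$$

Now use $Jv=1+O(z^{-1/3})$ in the second term, and $Jv(1-\sigma)=T_1/T$. ∎

Above the transition, the fluctuation bounds come from the following lemma.

**Lemma 8.** *Let $h=0$, $Jv\le1+C/z$ and $\chi\le z^{1+2a}$, and assume (G1). Then $\|f_0\|\le Cz^{-1/2}$, and (G2) holds.*

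*Proof.* Let $f$ be $f_0$ or $j^{*N}$, so that $f\le C/z$ and $\|f\|\le C\delta$. Put $F=\int S^3(f,t)\,dt$ and $\varphi(x)=\langle S^3_xF\rangle$. Then $\varphi\ge0$ and $\sum\varphi=\chi$. We claim that

$$\varphi=vf+Jv\,j*\varphi+O(\delta^4).\tag{28}$$

Expand as in Lemma 6, one order further. All one-point functions vanish by symmetry. So the only possible terms of order $\delta^3$ are integrals of

$$\vartheta(t,t')=\langle X^1_x(t)X^2_x(t')S^3(f',t'')\rangle_0,$$

where $f'$ is $f$ with the site $x$ removed.

Rotation invariance gives $\vartheta(t,t')=-\vartheta(t',t)$. The derivatives of $\vartheta$ in $t$ and $t'$ have degree four. Its jumps at coinciding times contain a commutator of norm $O(\delta/z)$, so they are $O(\delta^2/z)$. Hence $2\vartheta(t,t')=\vartheta(t,t')-\vartheta(t',t)=O(\delta^4)$, which proves (28).

Iterate (28) $\lceil z^{3/4}\rceil$ times and use (2):

$$\|f\|_D^2\le C\sum_{k\ge0}(f,j^{*k}*f)+Cz^{3/4}\delta^4+C\chi z^{-17/8}.$$

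The sum, taken on $\mathbb Z^d$, is at most $C/z$ for $f_0$ and at most $CN^{-1/2}/z$ for $j^{*N}$. The other terms are $O(z^{-9/8}\varepsilon^{-4})$. Lemma 2 completes the proof. ∎

We can now state the main result.

**Theorem.** *Fix $d\ge3$, $S\in\frac12\mathbb N$, the profile $\psi$, and $0<T_-<T_0$. There is $a>0$ such that the following hold for all sufficiently large $z$.*

1. *If $T\ge T_1(1+z^{-1-a})$, then $m_*=0$.*
2. *If $T_-\le T\le T_1(1-z^{-1-a})$, then $m_*\ge z^{-1/2-a}$, and*

$$|m_*-b(\xi)-\Phi(\xi)|\le m_*\,z^{-1-2a},\qquad \xi=J_0m_*/T .\tag{29}$$

*In particular, the Curie temperature is given by (1).*

*Proof.* Choose $a$ so that $3a$ is below the exponent $c$ in Proposition 7.

1. Take $h=0$ and increase $J$ from zero to $J_0/T$. At $J=0$, both (G1) and $\chi\le z^{1+2a}$ hold strictly. As long as they hold, Lemma 8 strictly improves (G1) and supplies (G2).

If $Jv<1-z^{-1/3}$, then (21) gives $\chi\le Cz^{1/3}$. Otherwise (G3) holds, and Proposition 7(b) gives $\chi\le Cz^{1+a}$. By continuity in $J$, neither bound can fail.

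Thus $\chi$ is bounded uniformly in $L$. Lemma 1(b) gives $\langle e^{hM^3}\rangle_{h=0}\le e^{Ch^2\chi|\Lambda|}$, so $m_*=0$.

2. Here $Jv\ge1$. Fix $h_0>0$ and take $L$ large. At $h=1$, (7) gives $A\le C$, and then (21) gives $m\ge c$.

Decrease $h$ towards $h_0$. Both $A$ and $m$ are continuous in $h$. By Proposition 5, the bound $A\le1/\varepsilon$ cannot become an equality while $m\ge\varepsilon z^{-1/2}$. Observe also that if $m\ge\varepsilon z^{-1/2}$ and $h=O(\delta^2)$, then (21) implies (G3).

Suppose that $m$ reaches $\varepsilon z^{-1/2}$. Then (21) gives $\xi=m/v+O(\delta^2)$. Since $\xi\ge h+m/v$, we have $h=O(\delta^2)$, and (G3) holds. Proposition 7(a) and (25) now give

$$m=v(1-\sigma)\xi+O(mz^{-1-2a})\ge m\big(T_1/T-Cz^{-1-2a}\big)>m,$$

a contradiction.

So (8) holds for all $h\in[h_0,1]$, and Proposition 7(a) applies whenever $h_0\le h\le\delta^2$. Let $L\to\infty$, and then let $h\downarrow0$ through points where the pressure is differentiable. ∎

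Two consequences illustrate (29). At fixed $T<T_0$, let $m_0$ be the positive mean-field magnetization and put $\xi_0=Jm_0$. The lower bound on $m_*$ excludes the root near zero, so linearization gives

$$m_*=m_0+\frac{\Phi(\xi_0)}{1-Jb'(\xi_0)}+O(z^{-1-2a}).$$

Near the transition, put $t=1-T/T_1$. Dividing (29) by $m_*$ and using (25) gives, for small $t\ge z^{-1-a}$,

$$m_*^2=\frac{30v^2}{6v+1}\;t\,\big[1+O(t+z^{-a})\big].$$

The square-root law thus holds with the corrected critical temperature even when $t$ is much smaller than the correction $\sigma$ itself. To first order, $T_1$ coincides with the value obtained from the effective potential in [2].

The theorem is asymptotic. It gives no explicit threshold for $z$, and hence no error bar for EuO, where $z\approx14$. It does not describe the window $|t|<z^{-1-a}$, which is expected to contain the true critical behaviour. Nor does it cover the nearest-neighbour model as $d\to\infty$, which is the subject of the conjecture in [7].
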